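# Foliations on topological manifolds: existence, and a four-dimensional exception

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which closed topological manifolds can be foliated. In dimension $n\neq4$, a $C^0$-foliation of dimension $p$ exists exactly when the tangent microbundle is a sum of microbundles of ranks $p$ and $n-p$. In particular, vanishing of the Euler characteristic suffices for a codimension-one foliation and for a flow without rest points. Dimension four is different: a closed $4$-manifold with a foliation of dimension $1$, $2$ or $3$ is smoothable. This is the only additional obstruction. These results answer a question of Baillif, Gabard and Gauld.

## 1. Introduction

Manifolds are topological and metrisable, and have no smooth structure unless one is mentioned. The letter $M$ always denotes a closed connected $n$-manifold. Its tangent microbundle $\tau M$ is the germ of $M\times M$ along the diagonal, projected to the first factor. Throughout, $p,q\ge1$ and $p+q=n$. "Near $C$" means "on some neighbourhood of $C$".

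**Definition 1.1.** A *foliation* of dimension $p$ and codimension $q$ is a maximal atlas with values in $\mathbb R^p\times\mathbb R^q$ whose changes of chart are locally of the form $(x,y)\mapsto(g(x,y),h(y))$. No differentiability is required.

For smooth manifolds the existence problem was solved by Thurston [27, 28]. Every plane field is homotopic to a $C^0$-foliation, and a codimension-one foliation exists if and only if the Euler characteristic $\chi$ vanishes. The criterion in dimension one is the same, by Hopf's theorem on vector fields.

Baillif, Gabard and Gauld [2] studied what happens outside this setting. They showed that every open metrisable manifold has a codimension-one foliation, whereas some non-metrisable ones have none. For closed manifolds they proved that a foliation of dimension or codimension one forces $\chi=0$. They asked whether the converse holds without a smooth structure, pointing out that the known proofs use triangulations [2, Remark 8.3].

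We settle the existence problem for closed manifolds in every dimension and codimension.

**Theorem 1.2.** *The manifold $M$ has a foliation of dimension $p$ if and only if both of the following hold:*

(i) *$\tau M\cong\xi\oplus\nu$ for some microbundles $\xi$ and $\nu$ of ranks $p$ and $q$;*

(ii) *either $n\ne4$, or $M$ is smoothable.*

Condition (i) is a lifting problem in homotopy theory. Condition (ii) comes from a rigidity statement that deserves to be isolated.

**Theorem 1.3.** *A closed $4$-manifold with a foliation of dimension $1$, $2$ or $3$ is smoothable.*

The question of [2] therefore has a positive answer in every dimension except four.

**Corollary 1.4.** *For $n\ge2$ the following are equivalent:*

(a) *$M$ has a codimension-one foliation;*

(b) *$M$ has a dimension-one foliation;*

(c) *$\chi(M)=0$, and $M$ is smoothable if $n=4$.*

*When they hold, $M$ also has a flow without rest points.*

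Thus every closed manifold of odd dimension at least $3$ is foliated in codimension one, including those that cannot be triangulated [14]. On the other hand, Example 7.1 is a $4$-manifold with $\chi=0$ whose tangent microbundle splits in every rank, but which has no foliation. So Thurston's principle fails in dimension four.

Let us situate these results. Foliations of open manifolds were reduced to homotopy theory by Haefliger [11]. On closed topological manifolds with $\chi=0$, Brown and Fadell [3] constructed non-singular path fields, the infinitesimal counterpart of a flow. The closest predecessor of Theorem 1.3 that we know is due to Galkin and Pochinka [10]. They smooth a $4$-manifold carrying a flow whose chain recurrent set consists of finitely many hyperbolic orbits. Such a flow supplies a decomposition into smoothable pieces, glued along $3$-manifolds. We also finish by such a gluing, but have to find the pieces with no hypothesis on the dynamics.

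Section 2 collects basic facts. Section 3 treats codimension at least two, by confining the difficulty to disjoint smoothable regions where Thurston's smooth theorem applies. In codimension one, Reeb stability rules out such a local argument, and Sections 4 and 5 give a direct construction. Its scheme (holes, toral cores, rolling up, worm galleries) is that of Thurston [28], as reworked by Meigniez [17], and we combine it with Asimov's round handles [1]. Theorem 1.3 is proved in Section 6, and Section 7 assembles the results.

## 2. Basic results

**Lemma 2.1.** *If $M$ has a foliation of dimension $p$, then (i) holds. If (i) holds with $p=1$ or $q=1$, then $\chi(M)=0$.*

**Proof.** A foliated atlas reduces the structure group of $\tau M$ to the simplicial group of germs $(g(x,y),h(y))$ fixing the origin. The homotopy $(g(x,ty),h(y))$, $0\le t\le1$, deformation retracts this group onto the subgroup of product germs. Hence $\tau M$ splits.

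A microbundle of rank one is a line bundle. It becomes trivial on some finite orientable cover of $M$. The Euler class of that cover then vanishes, and so does $\chi(M)$. ∎

**Lemma 2.2.** *Let $n=4$. Consider two vector bundles of rank $4$ over $M$ whose orientation systems are identified with that of $M$. If they have the same $w_2$, Euler number and rational $p_1$, they are isomorphic.*

**Proof** (compare [4]). Since $\pi_1SO(4)=\mathbb Z/2$ and $\pi_2SO(4)=0$, they are isomorphic over a $3$-skeleton. The remaining obstruction lies in $H^4(M;\pi_3SO(4))$, with local coefficients. The group $\pi_3SO(4)=\mathbb Z^2$ has a basis with $(e,p_1)=(\pm1,-2)$, and a reflection exchanges the two basis elements. If $M$ is orientable, the obstruction group is $\mathbb Z^2$ and is detected by $(e,p_1)$. Otherwise it is $\mathbb Z^2/(1,1)$ and is detected by $e$. ∎

**Proposition 2.3.** *If $M$ is smoothable, $n\le4$ and (i) holds, then $M$ has a foliation of dimension $p$.*

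**Proof.** If $p=1$ or $q=1$, use Lemma 2.1 and the theorems of Hopf and Thurston. Otherwise $p=q=2$. Microbundles of rank $2$ are vector bundles, and the invariants in Lemma 2.2 depend only on the underlying microbundle. So $TM\cong\xi\oplus\nu$ as vector bundles, and the resulting plane field is homotopic to a foliation [27]. ∎

Manifolds of dimension at most $3$ have PL structures, unique up to isotopy [12, 19]. A triangulated $4$-manifold is PL, by Perelman's theorem [20], and hence is smoothable.

**Lemma 2.4.** (a) *If $X$ is a compact triangulable manifold of dimension at most $4$, any triangulation of $\partial X$ extends to $X$ after subdivision.*

(b) *If two compact triangulable $4$-manifolds are glued along a compact locally flat $3$-dimensional submanifold of their boundaries, the union is triangulable.*

**Proof.** For (a), the given PL structure on $\partial X$ is isotopic to the one induced from $X$. Spread the isotopy over a collar. For (b), triangulate the common submanifold. Use (a) to extend over the rest of each boundary, and again to extend over each $4$-manifold. ∎

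We also need the relative form of smoothing in dimension three.

**Theorem 2.5** ([12, 19, 21]). *Let $S$ be a $3$-manifold without boundary and $C\subset S$ a closed set.*

(a) *A smooth structure defined near $C$ agrees near $C$ with a smooth structure on $S$.*

(b) *Suppose two smooth structures on $S$ agree near $C$, and let $D$ be compact. There is an arbitrarily small isotopy of the identity, with compact support in $S- C$, whose final map pushes the first structure forward to one that agrees with the second near $D$.*

## 3. Foliations of codimension at least two

**Theorem 3.1.** *If $n\ge5$, $q\ge2$ and (i) holds, then $M$ has a foliation of dimension $p$.*

We use four known theorems.

**(A) Topological Haefliger structures** (Thurston [26], using Mather [15]; see also [16]). The map $B\Gamma_k^0\to B\mathrm{Top}(k)$ is a weak equivalence. Hence any microbundle of rank $k$ over $M$ has charts $U\times V$, with $V\subset\mathbb R^k$ open, whose changes are locally of the form $(x,v)\mapsto(x,\gamma(v))$.

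**(B) Smoothing theory** (Kirby–Siebenmann [13, Essay V]). Let $U$ be an $n$-manifold without boundary, $n\ge5$, smoothed near a closed set $C$. Suppose a reduction of $\tau U$ to a rank $n$ vector bundle agrees near $C$ with the tangent bundle. Then it is homotopic, relative to a neighbourhood of $C$, to the reduction given by a smooth structure on $U$ that agrees with the given one near $C$.

**(C) The local h-principle for immersions** (Smale, Hirsch, Gromov; see [7, §7.2]). Let $U$ be a smooth $n$-manifold and $\Sigma\subset U$ a closed smooth hypersurface. Let $f:U\to\mathbb R^n$ be continuous and let $L:TU\to\mathbb R^n$ be a trivialisation. Suppose $f$ is smooth, with $df=L$, near a closed set $C$. Then over some neighbourhood of $\Sigma$ there is a homotopy $(f_t,L_t)$ of $(f,L)$, stationary near $C$, with $f_t$ arbitrarily close to $f$ and $L_1=df_1$.

**(D) Thurston's relative theorem** ([27]; for this form see [18, §1.1]). Let $Q$ be a compact smooth manifold and $q\ge2$. Let $F:Q\to\mathbb R^q$ be smooth, and let $\omega:TQ\to\mathbb R^q$ have constant rank $q$, with $\omega=dF$ near $\partial Q$. Then $Q$ has a smooth codimension-$q$ foliation which near $\partial Q$ is given by the levels of $F$.

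Let $U$ be an open subset of $M$. A *formal map* on $U$ is the germ along the diagonal of a continuous map $\phi(x,y)\in\mathbb R^n$ such that $(x,y)\mapsto(x,\phi(x,y))$ is an open embedding. Its *base map* is $f(x)=\phi(x,x)$. It is *holonomic* over an open set if there $\phi(x,y)=f(y)$ near the diagonal. In that case $f$ is a local homeomorphism on that set.

If $U$ is Riemannian, a pair $(f,L)$ as in (C) defines the formal map
$$\phi_{f,L}(x,y)=f(x)+L_x(\exp_x^{-1}y).$$

**Lemma 3.2.** *Let $n\ge5$, and let $\phi$ be a formal map on $U$, with base map $f$, holonomic near a closed set $C\subset U$. Then $U$ has a smooth structure, a Riemannian metric and a trivialisation $L$ with the following properties. Near $C$, the map $f$ is a local isometry and $L=df$. Moreover $\phi$ is homotopic to $\phi_{f,L}$ through formal maps with base map $f$, by a homotopy stationary near $C$.*

**Proof.** Near $C$, pull back the smooth structure and metric of $\mathbb R^n$ by $f$. The map $\phi(x,y)-f(x)$ trivialises $\tau U$. It thus gives a vector bundle reduction, which near $C$ is the tangent bundle.

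Apply (B), and extend the metric from near $C$. We obtain a vector bundle reduction of $\tau U\times[0,1]$, constant near $C$, which is the trivial one at $0$ and $(TU,\exp)$ at $1$. Its trivialisation over $U\times\{0\}$ and near $C\times[0,1]$ extends over $U\times[0,1]$. This is a homotopy of trivialisations of $\tau U$ ending at some $L\circ\exp^{-1}$. Add $f(x)$ to it. ∎

**Proof of Theorem 3.1.** There are three steps.

**Step 1 (Formal sections).** Apply (A) to $\xi$ and $\nu$ and take the sum. We find a neighbourhood $E$ of the diagonal in $M\times M$, with first projection $\pi$, covered by finitely many charts
$$(\pi,g_i):E_i\xrightarrow{\ \cong\ }U_i\times V_i,\qquad V_i\subset\mathbb R^p\times\mathbb R^q\ \text{open},\quad 1\le i\le m.$$
On overlaps $g_i$ is locally of the form $(\gamma'\times\gamma'')\circ g_j$. We may assume that $E_i$ contains the diagonal over $U_i$. Choose compact sets $A_i$ covering $M$ and open sets $U_i'$ with $A_i\subset U_i'\subset\overline{U_i'}\subset U_i$.

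A *formal section* is the germ along the diagonal of an open embedding $\phi(x,y)\in E$ with $\pi\phi(x,y)=x$. Put $s(x)=\phi(x,x)$. We only consider formal sections with $s(\overline{U_i'})\subset E_i$ for all $i$. This condition survives small changes of $s$, and the inclusion $\phi(x,y)=(x,y)$ satisfies it.

Over $U_i'$ a formal section is the same thing as the formal map $g_i\phi$. Whether it is holonomic does not depend on $i$. Where it is holonomic, the maps $g_is$ form an atlas with product changes of chart, and so define a foliation of dimension $p$.

**Step 2 (Cutting $M$ into small pieces).** *There are compact sets $R_i$, with $A_i\subset\operatorname{int}R_i$ and $R_i\subset U_i'$, and a formal section that is holonomic near the union of their frontiers $\partial R_i$.*

Suppose $\phi$ is holonomic near $C=\partial R_1\cup\dots\cup\partial R_{i-1}$. Apply Lemma 3.2 to $g_i\phi$ on $U_i'$, relative to $C\cap U_i'$. In the resulting smooth structure choose a compact smooth codimension-zero submanifold $R_i$ with $A_i$ in its interior. Over a neighbourhood $N$ of $\partial R_i$, concatenate three homotopies:

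- that of Lemma 3.2, from $g_i\phi$ to $\phi_{f,L}$;
- the homotopy $\phi_{f_t,L_t}$ supplied by (C);
- the linear homotopy from $\phi_{f_1,df_1}$ to $(x,y)\mapsto f_1(y)$.

The last consists of formal maps, because its two ends have the same $1$-jet in $y$ at $y=x$. All three are stationary near $C$, and they move the base map as little as we please.

Call the concatenation $\psi_t$. Choose $\lambda:N\to[0,1]$ with compact support and equal to $1$ near $\partial R_i$. Replace $g_i\phi(x,y)$ by $\psi_{\lambda(x)}(x,y)$ over $N$. The new formal section is holonomic near $C\cup\partial R_i$, which completes the induction.

**Step 3 (Filling the pieces).** The open sets
$$O_i=\operatorname{int}R_i-(R_1\cup\dots\cup R_{i-1})$$
are disjoint. They cover the complement of $\bigcup_j\partial R_j$, and their frontiers lie in this union. Hence $\phi$ is holonomic on $O_i$ outside a compact set. Let $Z_i\subset O_i$ be a compact neighbourhood of that set.

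Apply Lemma 3.2 to $g_i\phi$ on $O_i$, relative to $O_i-\operatorname{int}Z_i$. Choose a compact smooth codimension-zero submanifold $Q_i\subset O_i$ with $Z_i$ in its interior. Let $F$ and $\omega$ be smooth approximations of the $\mathbb R^q$-components of $f$ and $L$, unchanged near $\partial Q_i$.

By (D), $Q_i$ has a foliation that agrees near $\partial Q_i$ with the one defined by $\phi$. The $Q_i$ are disjoint and $\phi$ is holonomic outside them, so $M$ is foliated. ∎

## 4. Holes

In this section and the next, foliations have codimension one and are transversely oriented. Each face of a boundary is either *tangent* (a union of leaves) or *transverse*. Two foliations can be glued along a common tangent face if their transverse orientations match. They can be glued along a common transverse face if they induce the same transversely oriented foliation on it.

Let $J$ be a compact interval or a circle. A foliation of $X\times J$ is *horizontal* if it is transverse to the fibres $\{x\}\times J$ and transversely oriented by them. Equivalently, over small open subsets of $X$, a homeomorphism preserving each oriented fibre carries it to the product foliation by the slices $X\times\{t\}$. Horizontal foliations pull back under continuous maps of the base.

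Write $\mathbb S^1=\mathbb R/\mathbb Z$. For each compact interval $J$ fix an increasing homeomorphism $g_J:\operatorname{int}J\to\mathbb R$. A continuous map $u:X\to\mathbb S^1$ defines a horizontal foliation $\mathcal S(u,J)$ of $X\times J$. The two ends are tangent, and the other leaves are the components of the levels of
$$g_J(t)-u(x)\in\mathbb S^1.$$
Over a set where $u$ is constant, this is the product foliation. We extend $\mathcal S(u,J)$ to larger intervals by the product foliation.

The first lemma is Reeb's spinning construction, which in class $C^0$ needs no hypothesis on the holonomy.

**Lemma 4.1.** *Let $B$ be a closed manifold. Any horizontal foliation of $B\times\mathbb S^1$ extends to $B\times\mathbb S^1\times[0,\infty]$, transverse to the face at $0$ and tangent to the face at $\infty$. The transverse orientation at $\infty$ can be prescribed.*

**Proof.** For $r<\infty$, pull the foliation back by $(b,a,r)\mapsto(b,a+r)$. Near a point with $r=\infty$, lift $a$ to a real coordinate and use the coordinates $(b,a,w)$, where $w=a+r$. The leaves are the levels of $\tilde h_b(w)$, where $\tilde h_b$ is a continuous family of lifts of orientation-preserving circle homeomorphisms. Since $\tilde h_b(w)-w$ is bounded, putting $\tilde h_b(\infty)=\infty$ makes $(b,a,\tilde h_b(w))$ a foliated chart up to the face. Using $a-r$ instead of $a+r$ reverses the transverse orientation there. ∎

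**Corollary 4.2.** *Let $Z=R\times\mathbb S^1$, with $R$ a compact manifold. Suppose $\partial Z$ is identified, in any way, with a product $B\times\mathbb S^1$. Then every horizontal foliation of $B\times\mathbb S^1$ extends to $Z$, transversely to the boundary.*

**Proof.** Use Lemma 4.1 in a collar of $\partial Z$. What remains is a copy of $R\times\mathbb S^1$. Foliate it by the slices $R\times\{a\}$, and make this foliation tangent to the boundary by Lemma 4.1 again. Choose the transverse orientations to match. ∎

**Definition 4.3.** A *hole* is a pair $H=(X,\mathcal S)$. Here $X$ is a compact manifold with boundary, the *cross-section*, and $\mathcal S$ is a horizontal foliation of $\partial X\times[-1,1]$ which is the product foliation near $t=\pm1$.

Let $X'\subset\operatorname{int}X$ be a locally flat codimension-zero submanifold. We say that $H$ *reduces to* $(X',\mathcal S')$ if $(X-\operatorname{int}X')\times[-1,1]$ has a foliation which is the product foliation near $t=\pm1$, is transverse to the sides, and induces $\mathcal S$ and $\mathcal S'$ on them.

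Reduction is transitive. For a closed manifold $B$, let $B\times H$ be the hole with cross-section $B\times X$ and the pulled-back side foliation. If $H$ reduces to $H'$, then $B\times H$ reduces to $B\times H'$.

**Lemma 4.4 (From spheres to tori).** *Let $H=(D^2,\mathcal S(u_0,J))$, where $u_0:\partial D^2\to\mathbb S^1$ and $J\subset(-1,1)$. For $a\ge1$, the hole $\mathbb S^a\times H$ reduces to $\mathbb T^a\times H$.*

**Proof.** Embed $\mathbb T^a$ in $\mathbb R^{a+1}$ as a smooth hypersurface enclosing the origin. Since $\mathbb R^{a+1}-\{0\}\cong\mathbb S^a\times(-1,1)$, there is a smooth map $w:\mathbb S^a\times[-1,1]\to[-1,1]$, equal to the projection near both ends, with $0$ a regular value and $w^{-1}(0)\cong\mathbb T^a$.

Take $D^2=[-1,1]^2$ and define $\Phi:\mathbb S^a\times D^2\to D^2$ by $\Phi(\sigma,x,y)=(w(\sigma,x),y)$. The preimage $X'$ of a small central square is the product of $\mathbb T^a$ with that square. On the complement of $\operatorname{int}X'$, let $u$ be the composite of $\Phi$, radial projection and $u_0$.

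On the inner boundary, $u$ is the pull-back of $u_0$. On the outer boundary it is homotopic to that pull-back, so we can make the two equal by a change in a collar. Then $\mathcal S(u,J)$ gives the reduction. ∎

**Lemma 4.5 (Rolling up).** *For any hole $H=(Y,\mathcal S)$, the hole $\mathbb S^1\times H$ reduces to a hole whose cross-section lies in $I_0\times Y$, for an arc $I_0\subset\mathbb S^1$.*

**Proof.** Let $s$ be the coordinate on $\mathbb S^1$. Take a collar $\partial Y\times[-1,1]$ of the boundary, with coordinate $r$ and $\partial Y=\{r=1\}$. Put $Y_0=Y-\{r>0\}$.

In the annulus $A=\mathbb S^1\times[0,1]$ choose a disc $D\subset I_0\times(\frac12,1)$. The new cross-section will be $X'=D\times\partial Y$. Choose $u:A-\operatorname{int}D\to\mathbb S^1$ equal to $s$ for $r\le\frac12$ and constant for $r=1$. Regard $u$ as a map on $X=\mathbb S^1\times Y-\operatorname{int}X'$, equal to $s$ on $\mathbb S^1\times Y_0$.

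Choose $0<a<b<1$ such that $\mathcal S$ is the product foliation for $|t|\ge a$. Put $J_+=[a,b]$, $J_-=[-b,-a]$ and $g_\pm=g_{J_\pm}$. Foliate $X\times[a,1]$ by $\mathcal S(u,J_+)$ and $X\times[-1,-a]$ by $\mathcal S(u,J_-)$. Foliate $(A-\operatorname{int}D)\times\partial Y\times[-a,a]$ by the pull-back of $\mathcal S$. These foliations fit together. They induce the required foliation on the outer side and a horizontal one on $\partial X'\times[-1,1]$. Only $\mathbb S^1\times Y_0\times[-a,a]$ is unfoliated.

As $t\downarrow a$ we have $g_+(t)\to-\infty$ and $g_-(-t)\to+\infty$. So we can choose $a<c<d<b$ with $g_+(c)<g_-(-c)$. Erase the foliation in $\mathbb S^1\times Y_0\times[-d,d]$.

In the $(r,t)$-rectangle $[-1,0]\times[-d,d]$, take a half-disc $D'$ that meets the boundary exactly in its diameter $\{0\}\times[-c,c]$. Let $\Lambda$ be the other arc of $\partial D'$, and let $\Omega$ be the closure of
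$$(Y_0\times[-d,d])-(\partial Y\times D').$$
By Tietze's theorem there is a continuous $g:\Omega\to\mathbb R$ such that:

- $g=g_\pm(t)$ on $Y_0\times\{\pm d\}$ and on $\partial Y_0\times\{c\le\pm t\le d\}$;
- on $\partial Y\times\Lambda$, the function $g$ depends only on the point of $\Lambda$, and increases strictly from $g_+(c)$ at the upper end to $g_-(-c)$ at the lower end.

The levels of $g-s$ are graphs over $\Omega$, so they foliate $\mathbb S^1\times\Omega$. They continue the surrounding foliation, which is given near the interface by $g_\pm(t)-s$.

There remains $Z=\mathbb S^1\times\partial Y\times D'$. The foliation is transverse to $\partial Z$. It is horizontal there with respect to the circles $\partial D'$, oriented upwards along the diameter. Indeed, along the diameter this holds by construction. Along $\Lambda$ and at its two ends, it holds because $g$ is strictly increasing. Corollary 4.2 now fills $Z$. ∎

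## 5. Foliations of codimension one

**Theorem 5.1.** *If $n\ge5$ and $\chi(M)=0$, then $M$ has a transversely oriented codimension-one foliation.*

**Proof.** We use four steps.

**Step 1 (A circle of heights).** Embed $P=\mathbb S^1\times D^{n-2}$ smoothly and two-sidedly in a ball of $M$. Put $K=\partial P=\mathbb S^1\times\mathbb S^{n-3}$, and remove the interior of a tubular neighbourhood $K\times D^2$ to get $M'$. By Corollary 4.2, the foliation of $K\times\partial D^2$ by copies of $K$ extends to $K\times D^2$. It therefore suffices to extend this foliation to $M'$, transversely to the boundary.

Cutting $M'$ along $P$ gives a connected cobordism $W$ from $P$ to $P$, with side $K\times[0,1]$. As $W$ is homeomorphic to the complement in $M$ of an open $\mathbb S^1\times\mathbb R^{n-1}$, we have $\chi(W,P)=0$.

**Step 2 (Round handles).** Since $n\ge5$, the cobordism $W$ has a handle decomposition relative to $P$ ([13, Essay III], [22], [9, §9.1]). By the usual rearrangement and cancellation, we may take the handles in order of index, with indices between $1$ and $n-1$.

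We split $W$ into successive cobordisms $W_1,\dots,W_m$. Each will consist of two disjointly attached handles, of indices $k$ and $k+1$ with $1\le k\le n-2$. Auxiliary cancelling pairs will be created close to the side of $W$, away from all existing handles.

Suppose the first remaining handle $h$ has index $k\le n-3$. Create a cancelling pair $a,b$ of indices $k+1,k+2$. Use $h$ and $a$ for the next $W_j$, and put $b$ among the remaining handles. This replaces a remaining handle by one whose index is larger by two.

Eventually only handles $h_i$ of index $n-2$ and $h_i'$ of index $n-1$ remain. There are equally many of each, say $e$, because $\chi(W,P)=0$. Create $e$ cancelling pairs $a_i,b_i$ of indices $n-3,n-2$. Use first all the pairs $(a_i,h_i)$, and then all the pairs $(b_i,h_i')$.

Every level between two consecutive pieces is connected. Before the last $e$ pieces, all attaching spheres have codimension at least two in their level. The same is true of the last $e$ pieces when they are read from the top, where their indices become $1$ and $2$.

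Asimov's fundamental lemma [1] says that two such handles, attached disjointly to a connected smooth level, can be replaced by one round handle $\mathbb S^1\times D^k\times D^l$, where $l=n-1-k$. It applies here: joining the two attaching regions by a thickened arc gives a copy of their smooth boundary connected sum, and we can work over that copy.

Consequently
$$W_j=(V_j\times[-1,1])\cup(\mathbb S^1\times N),$$
where
$$N=\{(x,y)\in\mathbb R^k\times\mathbb R^l:\ |f(x,y)|\le1,\ |x||y|\le1\},\qquad f=|y|^2-|x|^2.$$
The two parts are glued along $\mathbb S^1\times\Sigma\times[-1,1]$, where $\Sigma=\mathbb S^{k-1}\times\mathbb S^{l-1}$, and $f$ continues the height $t$.

The manifold $V_j$ is the complement of a tubular neighbourhood of $\mathbb S^1\times\mathbb S^{k-1}$ in the lower level, and of $\mathbb S^1\times\mathbb S^{l-1}$ in the upper level. One of these cores has codimension at least two, so $V_j$ is connected.

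**Step 3 (Foliating $W_j$ except for small holes).** Let $J=[-\frac12,\frac12]$, and let $\theta$ be the coordinate on $\mathbb S^1$. Pull back $\mathcal S(\theta,J)$ to $\mathbb S^1\times N$ by $(\theta,z)\mapsto(\theta,f(z))$. The result is a foliation. Indeed, the map is a submersion away from $z=0$, and near $z=0$ the leaves are the graphs $\theta=g_J(f(z))+\text{const}$.

Take a collar $\Sigma\times\mathbb S^1\times[0,1]$ of $\Sigma\times\mathbb S^1$ in $V_j$, and a disc $D$ in the interior of the annulus $\mathbb S^1\times[0,1]$. On the annulus minus $\operatorname{int}D$, choose a circle-valued map $u$ equal to $\theta$ on $\mathbb S^1\times\{0\}$ and constant on $\mathbb S^1\times\{1\}$. Extend $u$ by this constant over the rest of $V_j$.

Then $\mathcal S(u,J)$ extends our foliation to all of $W_j$ except the hole $\Sigma\times H$, where $H=(D,\mathcal S(u|_{\partial D},J))$. Near the top, the bottom and the side of $W_j$, the leaves are the height levels.

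Apply Lemma 4.4 to each sphere factor of $\Sigma$ of positive dimension. The hole reduces to one or two disjoint copies of $\mathbb T^{n-3}\times H$; there are two when $k=1$ or $l=1$. Now apply Lemma 4.5 to each of the $n-3$ circle factors in turn, treating the unused factors as a closed manifold $B$. We are left with one or two holes whose cross-sections $X$ lie in disjoint balls
$$\Delta\cong I_0^{n-3}\times D^2\subset\operatorname{int}V_j.$$

**Step 4 (Worm galleries).** The manifold $M'$ is the cyclic union of the $W_j$. Insert a product cobordism above and below each $W_j$, and foliate it by levels. A collar of $\partial M'$ has the form $K\times[0,1]\times\mathbb S^1$ and is also foliated by levels. For each hole reserve a ball in the interior of $K\times[0,1]$, these balls being pairwise disjoint.

Since $V_j$ is connected, some compactly supported isotopy of $\operatorname{int}V_j$ moves its one or two balls $\Delta$ into their reserved balls. We can make it fix the balls reserved for the other pieces: shrink each $\Delta$, then push it along a path.

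Run this isotopy upwards in the product above $W_j$, and downwards in the product below $W_j$. The traces of $X$ prolong the hole at both ends to the same subset of its reserved ball. Join the two ends by going round the collar of $\partial M'$ with this subset held fixed.

Each hole now lies in an embedded $X\times\mathbb S^1$, and these sets are disjoint. Erase the foliation inside them. The remaining foliation is transverse to each $\partial X\times\mathbb S^1$ and induces a horizontal foliation on it. Corollary 4.2 fills them all. ∎

## 6. Foliated four-manifolds are smoothable

In this section $n=4$. We shall cover $M$ by foliated boxes in general position and triangulate them one after another. When $q=2$, general position in the transverse direction comes from plane topology. When $q=3$, we first change the foliation.

A *transverse smoothing* of a foliation on an open set is a foliated atlas there for which the maps $h$ of Definition 1.1 are smooth. It gives transversals a smooth structure that is invariant under holonomy.

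**Proposition 6.1.** *If a closed $4$-manifold has a dimension-one foliation, then it has one with a transverse smoothing.*

**Proof.** A *clock* is a continuous function $t$, defined on an open set, which is strictly monotone along small arcs of leaves. Together with a transverse coordinate it gives local foliated charts, so its levels are $3$-manifolds. If $S$ is a relatively compact open subset of a level, short leaf segments through $S$ form a product *slab*, with $t$ as second coordinate.

Cover $M$ by compact sets $K_1,\dots,K_m$, each with a clock near it. Suppose we have a foliation with a clock near every $K_l$ and a transverse smoothing near $C=K_1\cup\dots\cup K_{j-1}$. We change it so that it has a transverse smoothing near $C\cup K$, where $K=K_j$, and still has a clock near every $K_l$.

**Step 1 (Smoothing between levels).** Let $t$ be the clock near $K$. Each level of $t$ is smoothed near $C$. Extend this structure over the level by Theorem 2.5(a), and propagate it across a thin slab containing the nearby part of $K$.

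By compactness we obtain $t_0<\dots<t_r$, with $t(K)\subset(t_0,t_r)$, and transverse smoothings $\Sigma_i$ defined near $K\cap t^{-1}[t_{i-1},t_i]$. Each agrees with the given smoothing near $C$.

**Step 2 (Twisting at the interfaces).** For $0<i<r$, choose disjoint thin slabs
$$Q_i=S_i\times[t_i,t_i+\varepsilon]\ \supset\ K\cap t^{-1}[t_i,t_i+\varepsilon]$$
on whose closures both $\Sigma_i$ and $\Sigma_{i+1}$ are defined. These give two smooth structures on $S_i$. They agree near the projection $C_i$ of $C\cap Q_i$, which is closed in $S_i$. Let $D_i$ be the projection of $K\cap Q_i$, which is compact.

Theorem 2.5(b) gives an arbitrarily small isotopy $k_s$, with compact support in $S_i-C_i$, whose final map $k$ carries $\Sigma_i$ to $\Sigma_{i+1}$ near $D_i$. Parametrise it by $s\in[t_i,t_i+\varepsilon]$, and make it stationary near the ends. In $Q_i$ replace the leaf segments by the arcs
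$$s\mapsto(k_s(y),s),\qquad y\in S_i.$$
This defines a new foliation, unchanged near $C$.

On $Q_i$, give the new foliation the transverse smoothing defined by $\Sigma_i$ on the initial point $y$. Between the slabs keep the $\Sigma_i$. By the choice of $k$, these smoothings fit together near $K$. They agree with the given one near $C\cap K$. Hence there is a transverse smoothing near $C\cup K$.

**Step 3 (The clocks survive).** Let $t'$ be an old clock near some $K_l$. Choose $\varepsilon$ first, so small that all slab segments passing close to $K_l$ lie in a fixed compact subset of the domain of $t'$. Choose the isotopies afterwards.

Write $\alpha=t_i$ and $\beta=t_i+\varepsilon$. On new arcs passing close to $K_l$ put
$$t''(k_s(y),s)=t'(y,\alpha)+\kappa(y)\big(t'(y,s)-t'(y,\alpha)\big),$$
where
$$\kappa(y)=\frac{t'(k(y),\beta)-t'(y,\alpha)}{t'(y,\beta)-t'(y,\alpha)}.$$
The denominator is bounded away from zero. If the isotopies are small enough, $\kappa$ is therefore defined and positive, and $t'$ varies in the same direction on the old segments through $y$ and $k(y)$.

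The function $t''$ agrees with $t'$ at both ends of the slab and over points outside the support of the isotopy. Extended by $t'$ outside the slabs, it is a clock near $K_l$ for the new foliation. This completes the induction. ∎

The next lemma allows a curve to be put in general position with respect to curves that meet one another wildly.

**Lemma 6.2.** *Let $A_1,\dots,A_r$ be $1$-submanifolds of an open annulus, each closed as a subset. There is an essential simple closed curve that meets their union in finitely many points. Near each of these points the union is a single arc, the curve crosses it, and every $A_k$ is either absent or equal to that arc.*

**Proof.** Let $Z$ be the union, over $k\ne l$, of the frontiers of $A_k\cap A_l$ in $A_k$. Each frontier is closed and nowhere dense in a $1$-manifold. So $Z$ is closed and zero-dimensional, and some essential simple closed curve misses it.

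Near a point outside $Z$, any two $A_k$ through that point coincide. Thus $\bigcup_k A_k-Z$ is a closed $1$-submanifold of the complement of $Z$. It is a subcomplex of some triangulation of that surface, so ordinary general position applies. ∎

**Proof of Theorem 1.3.** A codimension-one foliation has a transverse dimension-one foliation, by Siebenmann [23, Theorem 6.26]. By Proposition 6.1 we may therefore assume that either $p=q=2$, or $p=1$, $q=3$ and there is a transverse smoothing. In the second case all transverse coordinates are taken to be smooth.

Cover $M$ by finitely many foliated charts $U_a\cong\mathbb R^p\times\mathbb R^q$, with projections $\pi_a$ to $\mathbb R^q$. Choose relatively compact open sets $U_a'\subset U_a$ that still cover $M$.

Call a foliated chart $U\cong\mathbb R^p\times\mathbb R^q$ *small* if it has two properties:

- it lies in some $U_a'$;
- whenever it meets $U_a'$, it lies in $U_a$, and $\pi_a|_U$ is the projection of $U$ to $\mathbb R^q$ followed by an embedding.

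Every point is the centre of a small chart.

A *box* is a set $P\times T$ in foliated coordinates $\mathbb R^p\times O$ that differ from those of a small chart by a change of the leafwise coordinate. Here $O\subset\mathbb R^q$ is open, and $P\subset\mathbb R^p$ and $T\subset O$ are closed discs. Its *rim* is $\partial P\times T$ and its *extension* is $P\times O$. It *belongs to* $a$ if its small chart meets $U_a'$. We may then identify $T$ with its image $\pi_a(T)\subset\mathbb R^q$.

**Step 1 (General position along the leaves).** *The interiors of finitely many boxes cover $M$, and the following holds.*

**(R)** *Every point $z$ is the centre of a foliated chart in which the extensions of the boxes whose rims contain $z$ are distinct coordinate half-spaces $\{x_k\ge0\}$.*

Suppose finitely many boxes satisfy (R), and take a small chart. By compactness of $M$, it suffices to add boxes covering its unit bidisc $D^p\times D^q$ while preserving (R). For $c=0,\dots,q$, consider the disjoint shells $A_c=\{c+1<|x|<c+2\}$.

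Fix $c$ and $y_0\in D^q$. If $p=1$, the old rims meet the plaque $\mathbb R\times\{y_0\}$ in a closed discrete set. Choose an interval $P\supset D^1$ with ends in $A_c$ avoiding this set. Then $\partial P\times O$ misses the old rims for a small neighbourhood $O$ of $y_0$.

If $p=2$, the old rims meet the plaque in finitely many closed $1$-submanifolds, with only isolated double crossings. Choose a disc $P\supset D^2$ whose boundary lies in $A_c$, avoids the double points and crosses these curves at finitely many points $z_1,\dots,z_v$.

Near $(z_k,y_0)$, condition (R) gives a leafwise coordinate $\zeta(x,y)=(\zeta_1,\zeta_2)$ in which the extension of the relevant old box is $\{\zeta_1\ge0\}$. After composing with a fixed local homeomorphism of the plane, we may also assume that $P$ is $\{\zeta_2(\cdot,y_0)\ge0\}$ near $z_k$.

The embeddings $\zeta(\cdot,y)^{-1}\circ\zeta(\cdot,y_0)$ of a neighbourhood of $z_k$ depend continuously on $y$, and equal the inclusion at $y_0$. By Edwards–Kirby [6], there is a continuous family of homeomorphisms $h_y$ of $\mathbb R^2$, for $y$ in a neighbourhood $O$ of $y_0$, with $h_{y_0}=\mathrm{id}$, that agrees with these embeddings on fixed neighbourhoods of all the $z_k$. Use the coordinates $(x,y)\mapsto(h_y(x),y)$. Near the crossings, $P\times O$ is then $\{\zeta_2\ge0\}$. Elsewhere $\partial P\times O$ misses the old rims, provided $O$ is small.

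In both cases we can shrink $O$ so that every box $P\times T$ with $T\subset O$ has the following properties. It can be added on its own without violating (R), its rim lies in $A_c\times O$, and it contains $D^p\times T$. We can use the same $O=O(y_0)$ for all $c$.

Now cover $D^q$ by the interiors of finitely many smooth closed discs $T$, each inside some $O(y_0)$. Colour them with $0,\dots,q$ so that discs of equal colour are disjoint. For instance, thicken the handles of a fine triangulation and colour them by index. Over a disc of colour $c$, add the box constructed for the shell $A_c$.

The new rims are pairwise disjoint: those of different colours lie in different shells, and those of equal colour lie over disjoint discs. So (R) is preserved.

**Step 2 (General position across the leaves).** Number the boxes $B_i=P_i\times T_i$. We shrink the discs $T_i$ slightly, one at a time. This preserves (R) and the covering property. We arrange the following.

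**(W)** *For each $a$, the discs $\pi_a(T_i)$ of the boxes belonging to $a$ are subcomplexes of one triangulation of $\mathbb R^q$. Near any point, those whose boundaries contain it are distinct coordinate half-spaces in some local chart.*

If $q=3$, use Sard's theorem to make each new smooth sphere $\partial T_i$ transverse to all intersections of the earlier spheres, in each of the finitely many relevant charts. Such a transverse arrangement can be triangulated.

If $q=2$, pull back the earlier boundary curves from all the relevant charts to a thin open annulus just inside $T_i$. Use Lemma 6.2 to choose the new boundary. In each chart the curves then have finitely many double crossings and no triple points. They form a finite planar graph, which is tame. This proves (W).

**Step 3 (The boxes are attached along $3$-manifolds).** Put $M_j=B_1\cup\dots\cup B_j$, and let $X_j$ be the closure of $B_j-M_{j-1}$.

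Near any point, combine the leafwise coordinates from (R) with the transverse coordinates from (W). Each box is then empty, everything, a half-space $\{x_k\ge0\}$ or $\{y_l\ge0\}$, or a quadrant $\{x_k\ge0,\ y_l\ge0\}$. Different boxes involve different coordinates.

A non-empty union of such half-spaces and quadrants has the form $\{v\ge0\}$, where $v$ is a maximum of minima of the coordinates involved. Adding $\lambda$ to all these coordinates adds $\lambda$ to $v$. So $v$ can itself be taken as a coordinate.

Locally, therefore, each of $B_j$ and $M_{j-1}$ is empty, everything or a half-space, and when both are half-spaces they are defined by two different coordinates. It follows that $M_j$ and $X_j$ are compact $4$-manifolds, and that $X_j\cap M_{j-1}$ is a locally flat $3$-dimensional submanifold of both $\partial X_j$ and $\partial M_{j-1}$. By Lemma 2.4(b), it remains to triangulate each $X_j$.

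**Step 4 (Triangulating $X_j$).** Choose $a$ with $B_j\subset U_a'$. Every box meeting $B_j$ belongs to $a$. In $U_a$, such a box $B_i$ is a union of discs $P_i(y)\times\{y\}$, for $y\in T_i$.

Take the triangulation from (W). For a closed simplex $\sigma\subset T_j$, let $I(\sigma)$ be the set of $i\le j$ such that $B_i$ belongs to $a$ and $\sigma\subset T_i$. Consider a function $\epsilon:I(\sigma)\to\{+,0,-\}$ with $\epsilon(j)\ne-$. Define the *piece* $Z(\sigma,\epsilon)$ to be the set of $(x,y)$ such that $y\in\sigma$ and, for each $i\in I(\sigma)$,
$$x\in\begin{cases}P_i(y)&\text{if }\epsilon(i)=+,\\ \partial P_i(y)&\text{if }\epsilon(i)=0,\\ \mathbb R^p-\operatorname{int}P_i(y)&\text{if }\epsilon(i)=-.\end{cases}$$

By (R), the projection of a non-empty piece to $\sigma$ is a proper topological submersion whose fibres are compact manifolds, possibly with boundary. Such a map is a fibre bundle [23, §6]. Hence the piece is homeomorphic to $F\times\sigma$, with $\dim F\le2$, and is a triangulable manifold.

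The interior of a piece is given by $y\in\operatorname{int}\sigma$ and by making the conditions with sign $\pm$ strict. These interiors partition $B_j$.

A boundary point of $Z(\sigma,\epsilon)$ lies in the interior of some $Z(\sigma',\epsilon')$. Here $\sigma'$ is $\sigma$ or a face of it, $I(\sigma')\supset I(\sigma)$, and $\epsilon'(i)\in\{\epsilon(i),0\}$ for $i\in I(\sigma)$. That whole piece is then contained in $\partial Z(\sigma,\epsilon)$. So the boundary of each piece is a union of pieces of lower dimension.

Induction on dimension, using Lemma 2.4(a), now triangulates $B_j$ with every piece as a subcomplex. A point in the interior of $Z(\sigma,\epsilon)$ lies in $B_i$, for $i<j$, exactly when $i\in I(\sigma)$ and $\epsilon(i)\ne-$. Thus $B_j-M_{j-1}$ is a union of interiors of pieces, and its closure $X_j$ is a subcomplex.

Hence $M$ is triangulable, and therefore smoothable. ∎

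## 7. Consequences

**Proof of Theorem 1.2.** Conditions (i) and (ii) are necessary by Lemma 2.1 and Theorem 1.3. Conversely, assume that they hold.

If $n\le4$, then $M$ is smoothable and Proposition 2.3 applies. If $n\ge5$ and $q\ge2$, use Theorem 3.1. If $n\ge5$ and $q=1$, then $\chi(M)=0$ by Lemma 2.1, and Theorem 5.1 applies. ∎

**Proof of Corollary 1.4.** Siebenmann's theorem [23, Theorem 6.26] shows that (a) implies (b). Lemma 2.1 and Theorem 1.3 show that (b) implies (c).

Assume (c). For $n\le4$, the theorems of Thurston and Hopf give (a) and a flow without rest points. For $n\ge5$, Theorem 5.1 gives a transversely oriented codimension-one foliation. A dimension-one foliation transverse to it is oriented, so its leaves are the orbits of a flow, by Whitney [29]. ∎

Condition (ii) of Theorem 1.2 does not follow from condition (i).

**Example 7.1.** Let $E$ be Freedman's $E_8$-manifold [8], and put
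$$M=E\,\#\,E\,\#\,9(\mathbb S^1\times\mathbb S^3).$$
Then $\chi(M)=0$. The intersection form of $M$ is definite and not diagonalisable, so $M$ is not smoothable, by Donaldson [5]. By Theorem 1.3 it has no foliation of dimension $1$, $2$ or $3$.

However, its Kirby–Siebenmann invariant vanishes. This invariant is the only obstruction to reducing $\tau M$ to a rank $4$ vector bundle $\eta$ [9, §§8.3, 8.7]. Such a bundle has $w_2=0$ and $e=0$, and $p_1=48$ by the signature theorem.

Choose $v\in H^2(M;\mathbb Z)$ with $v^2=12$, and let $\lambda$ be the complex line bundle with $c_1(\lambda)=2v$. Lemma 2.2 gives $\eta\cong\lambda\oplus\mathbb R^2$. So $\tau M$ satisfies (i) for each of $p=1,2,3$.

A topological flow without rest points has local cross-sections, but these need not be manifolds. Its orbits therefore need not form a foliation in the sense of Definition 1.1, and Theorem 1.3 does not apply to it. Our results leave this one case of Hopf's theorem open.

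**Question 7.2.** Is a closed $4$-manifold that carries a flow without rest points necessarily smoothable?

For the low-dimensional smoothing results used above, see also [24, 25].
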